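\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\bX}{\boldsymbol{X}}
\newcommand{\bL}{\boldsymbol{L}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Nearby Lagrangians in orbifold cotangent bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a closed exact Lagrangian suborbifold of the cotangent bundle of a closed orbifold, we ask whether it is homotopy equivalent to the zero section, as Abouzaid and Kragh proved for manifolds. We show that it is when all isotropy groups are solvable, and that the statement fails for every non-solvable finite group $G$. In fact, the cotangent bundle of any sufficiently large linear $G$-sphere then contains an invariant exact Lagrangian sphere without fixed points, although the zero section has fixed points.

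For these spheres we determine all equivariant homotopy types of nearby Lagrangians. The examples come from a method of removing the double points of a Lagrangian immersion by means of the $s$-cobordism theorem.
\end{abstract}
\maketitle

\section{Introduction}
Cotangent bundles are where Morse theory and Lagrangian Floer theory meet. The graph of the differential of a Morse function on a closed connected manifold $Q$ is a closed exact Lagrangian submanifold of $T^*Q$, and its Floer complex with the zero section is the Morse complex. An arbitrary closed exact Lagrangian submanifold of $T^*Q$ is called a \emph{nearby Lagrangian}. After work of Fukaya--Seidel--Smith \cite{FSS} and Nadler \cite{N}, Abouzaid \cite{A} and Kragh \cite{K} proved that every nearby Lagrangian projects to $Q$ by a homotopy equivalence, which is even simple \cite{AK}. Arnold's conjecture that it is Hamiltonian isotopic to the zero section was recently disproved in \cite{OAI}, by an example which is still diffeomorphic to the base.

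Cho and Hong \cite{CH} constructed Morse--Smale--Witten complexes for orbifolds as a first step towards Lagrangian Floer theory on orbifolds. Both subjects have since been developed further, Morse theory in \cite{BL,BLi} and Floer theory in \cite{CH2,COW,MSS}. It is then natural to ask how much of the rigidity of Lagrangian submanifolds survives on orbifolds, and the theorem of Abouzaid and Kragh is the basic test.

In this paper, we find exactly for which isotropy groups that theorem remains true. The homotopy type of an orbifold is understood to include its isotropy groups. Thus, for a global quotient $[M/G]$, the question is whether an invariant nearby Lagrangian $L\subset T^*M$ is $G$-homotopy equivalent to $M$. The answer has two parts.

The first is a rigidity statement. If all isotropy groups of a closed orbifold are solvable, then every nearby Lagrangian is homotopy equivalent to it (Theorems \ref{thm:solv} and \ref{thm:orb}). Whatever the isotropy groups are, the two have the same real homology, and so do their inertia orbifolds. This part follows rather quickly from the manifold case and Smith theory.

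The second part, which is our main result, is that solvability cannot be weakened at all. For every non-solvable finite group $G$, and every representation $V$ which contains enough copies of the regular one, there is an invariant exact Lagrangian sphere $L\subset T^*S(V)$ all of whose isotropy groups are solvable. So $[L/G]$ misses entire singular strata of the cotangent bundle, and it is not homotopy equivalent to $[S(V)/G]$. More precisely, the $G$-homotopy types of nearby Lagrangians in $T^*S(V)$ correspond bijectively to the families of subgroups of $G$ which are closed under extensions by groups of prime order (Theorem \ref{thm:main} and Corollary \ref{cor:class}).

The topological source of these examples is the existence of actions on discs without fixed points, due to Floyd--Richardson \cite{FR} and Oliver \cite{O}. The role of solvability there goes back to Dress \cite{D}. A family of functions on such a disc easily generates an \emph{immersed} Lagrangian without fixed points, and the whole difficulty is to make it embedded. Double points are critical points of the difference function $F(y,w)-F(y,w')$ of a generating function $F$. They cannot in general be cancelled by Morse theory, because the cancellation destroys the form of the function as a difference. We show that this constraint disappears when $y$ ranges over a sphere of very large dimension. One can then make the difference function constant along a large critical set, and prescribe its first order perturbation there arbitrarily. The embedding problem becomes the problem of trivializing one cobordism (Theorem \ref{thm:gen}).

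The study of Lagrangians through difference functions and Whitehead torsion goes back to Eliashberg and Gromov \cite{EG}. The idea of coupling a generating function to a sphere of large dimension is suggested by \cite{OAI}, where the base is $S^9\times S^{N-1}$ with $N$ large, but we use no result of that paper. We remark that our dimensions are not explicit, and that we do not determine the diffeomorphism type of a nearby Lagrangian in the solvable case.

The paper is arranged as follows. Section \ref{sec:gq} treats global quotients and contains the statement of the main theorem. In Section \ref{sec:gen}, we construct generating functions without double points under a topological assumption. In Section \ref{sec:dom}, we find domains which satisfy this assumption and prove the main theorem. Section \ref{sec:orb} extends the rigidity statement to orbifolds which need not be global quotients.

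\section{Nearby Lagrangians for global quotients}\label{sec:gq}
Let a finite group $G$ act smoothly on a closed manifold $M$. The induced action on $T^*M$ preserves the Liouville form $\lambda$. We write $\pi:T^*M\to M$ for the projection.

\begin{definition}
A \emph{nearby Lagrangian} for $(M,G)$ is a closed, embedded, $G$-invariant Lagrangian submanifold $L\subset T^*M$ such that $\lambda|_L$ is exact and $L$ meets every component of $T^*M$.
\end{definition}

All that we need from Floer theory is the following statement.

\begin{theorem}[\cite{A,K}]\label{thm:AK}
Let $Q$ be a closed connected manifold and $L\subset T^*Q$ a non-empty closed exact Lagrangian submanifold. Then $L$ is connected and $\pi:L\to Q$ is a homotopy equivalence.
\end{theorem}

\subsection{Fixed point sets}
For a subgroup $H\le G$, restriction of covectors identifies $(T^*M)^H$ with $T^*(M^H)$, and it respects the Liouville forms. Given a nearby Lagrangian $L$ and a component $C$ of $M^H$, we put $L_C=L^H\cap T^*C$.

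\begin{lemma}\label{lem:fix}
Either $L_C$ is empty or $\pi:L_C\to C$ is a homotopy equivalence.
\end{lemma}
\begin{proof}
At a point of $L_C$, the tangent space of $T^*M$ is the symplectically orthogonal sum of its $H$-invariant part and the kernel of the averaging operator. The tangent space of $L$ splits accordingly into two isotropic subspaces. Their sum is Lagrangian, so each is Lagrangian in its summand. Hence $L_C$ is a closed exact Lagrangian submanifold of $T^*C$, and Theorem \ref{thm:AK} applies.
\end{proof}

\begin{lemma}\label{lem:smith}
Let $H'$ be a normal subgroup of prime index in $H$. Let $C$ be a component of $M^H$, and $C'$ the component of $M^{H'}$ containing it. If $L_{C'}$ is non-empty, then so is $L_C$.
\end{lemma}
\begin{proof}
The group $H/H'\cong\ZZ/p$ acts on $C'$ and on $L_{C'}$. By Lemma \ref{lem:fix}, the equivariant map $L_{C'}\to C'$ is an isomorphism on mod $p$ homology. By Smith theory for the mapping cylinder \cite[Chapter III]{Br}, so is its restriction to the fixed sets of $H/H'$. In particular this restriction is onto on components, and $C$ is one of the components of the target.
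\end{proof}

\begin{theorem}\label{thm:solv}
For every solvable subgroup $H\le G$, the map $\pi:L^H\to M^H$ is a homotopy equivalence. If all isotropy groups of $M$ are solvable, then $\pi:L\to M$ is a $G$-homotopy equivalence.
\end{theorem}
\begin{proof}
Apply Lemma \ref{lem:smith} along a subnormal series from the trivial group to $H$ with quotients of prime order. It shows that $L_C\neq\emptyset$ for every component $C$ of $M^H$, and Lemma \ref{lem:fix} gives the first statement. If all isotropy groups are solvable, then $M^H$ and $L^H$ are both empty for the remaining subgroups $H$. The second statement now follows from the equivariant Whitehead theorem.
\end{proof}

\subsection{Separating families}
Lemma \ref{lem:smith} leads to the following notion from \cite{O}.

\begin{definition}
A \emph{separating family} is a non-empty set $\CF$ of subgroups of $G$ which is closed under conjugation and passage to subgroups, and which contains $H$ whenever it contains a normal subgroup of prime index in $H$.
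\end{definition}

The solvable subgroups form the smallest separating family. So there is more than one such family exactly when $G$ is not solvable. We write $E\CF$ for the classifying $G$-complex of $\CF$, whose $H$-fixed set is contractible for $H\in\CF$ and empty otherwise.

Let $S(V)$ be the unit sphere of an orthogonal representation $V$. Our main theorem says that for large $V$, Lemma \ref{lem:smith} is the only restriction on the fixed sets.

\begin{theorem}\label{thm:main}
For every finite group $G$ there is an integer $k\geq 2$ with the following property. Let $V$ be an orthogonal representation containing $k$ copies of the regular representation, and let $\CF$ be a separating family. Then there is a nearby Lagrangian $L$ for $(S(V),G)$, diffeomorphic to a sphere, such that
$$L^H\neq\emptyset\iff H\in\CF.$$
\end{theorem}

The proof is given in Sections \ref{sec:gen} and \ref{sec:dom}. We first draw the consequences.

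\begin{corollary}\label{cor:class}
For $V$ as above, the $G$-homotopy types of nearby Lagrangians for $(S(V),G)$ are exactly those of the spaces $S(V)\times E\CF$, where $\CF$ is a separating family. Different families give different types.
\end{corollary}
\begin{proof}
All fixed sets of $S(V)$ are non-empty and connected. Given $L$, the family $\CF=\{H\mid L^H\neq\emptyset\}$ is therefore separating by Lemma \ref{lem:smith}. The projection and the classifying map give a $G$-map $L\to S(V)\times E\CF$, which is a homotopy equivalence on all fixed sets by Lemma \ref{lem:fix}. The family is determined by the $G$-homotopy type, and every family occurs by Theorem \ref{thm:main}.
\end{proof}

\begin{corollary}\label{cor:iff}
A finite group $G$ is solvable if and only if, for every closed $G$-manifold $M$, every nearby Lagrangian for $(M,G)$ is $G$-homotopy equivalent to $M$.
\end{corollary}
\begin{proof}
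Combine Theorem \ref{thm:solv} with Theorem \ref{thm:main} for the family of solvable subgroups.
\end{proof}

\begin{example}\label{ex:A5}
The group $A_5$ has two separating families, namely all subgroups and all proper subgroups. For large $V$ there are thus exactly two equivariant homotopy types of nearby Lagrangians in $T^*S(V)$. A Lagrangian $L$ of the second type is disjoint from $T^*S(V^{A_5})$. The orbifold $[L/A_5]$ has no point with isotropy group $A_5$, so no map from $[S(V)/A_5]$ to $[L/A_5]$ is injective on isotropy groups.
\end{example}

\section{Generating functions on linear spheres}\label{sec:gen}
Let $U$ be an orthogonal representation on which $G$ acts effectively. Let $Z\subset U$ be an \emph{invariant domain}, that is, a non-empty compact invariant submanifold of codimension $0$ with smooth boundary. We denote by $t$ the signed distance to $\partial Z$, negative inside $Z$, and put $\nu=\nabla t$. Fix $r>0$ so small that $\{|t|\le 4r\}$ lies in a tubular neighborhood of $\partial Z$. In this region $t$ is smooth and $t(w+s\nu(w))=t(w)+s$. The domains
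$$Z^-=\{t\le -2r\},\qquad Z^+=\{t\le r\}$$
are equivariantly diffeomorphic to $Z$. For $(w,w')\in U\times U$ we write
$$d=|w-w'|,\qquad e=(w-w')/d,\qquad t_1=t(w),\qquad t_2=t(w').$$

Consider the $G$-manifold with corners
\begin{equation}\label{eq:W}
W=\{(w,w')\in Z^-\times Z\mid d\ge r\}.
\end{equation}
It is a bundle over $Z^-$, whose fiber over $w$ is $Z$ with an open ball around $w$ removed. We regard it as a cobordism from $\partial_0W=\{d=r\}$ to $\partial_1W=Z^-\times\partial Z$. The part of $W$ over $\partial Z^-$ is called its \emph{side}.

\begin{assumption}\label{ass}
The cobordism $W$ is $G$-diffeomorphic to $\partial_0W\times[0,1]$, in such a way that $\partial_iW$ corresponds to $\partial_0W\times\{i\}$.
\end{assumption}

Let $F:S(V)\times Z^+\to\RR$ be a smooth invariant function, and put
$$L_F=\{(y,w)\mid \partial_wF(y,w)=0\},\qquad \iota_F(y,w)=(y,\partial_yF(y,w))\in T^*S(V).$$
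Suppose that $0$ is a regular value of $\partial_wF$ and that $L_F$ avoids the boundary. Then $L_F$ is a closed $G$-manifold and, as for any generating function, $\iota_F$ is an equivariant Lagrangian immersion with $\iota_F^*\lambda=dF$. The goal of this section is the following.

\begin{theorem}\label{thm:gen}
Under Assumption \ref{ass}, there is an integer $k$ such that for every orthogonal representation $V$ containing $k$ copies of the regular representation, there is an invariant function $F:S(V)\times Z^+\to\RR$ with the following properties.
\begin{enumerate}
\item $\partial_\nu F<0$ on $S(V)\times\partial Z^+$.
\item $0$ is a regular value of $\partial_wF$.
\item $\iota_F:L_F\to T^*S(V)$ is injective.
\item $L_F$ bounds a compact manifold which is homotopy equivalent to $Z$.
\end{enumerate}
\end{theorem}

Let us explain the idea before the proof. If $F(y,w)=\la y,j(w)\ra-\varphi(w)$ for an embedding $j:Z^+\to V$, then $F(y,w)-F(y,w')$ has just two critical points in $y$. The double points of $\iota_F$ then correspond to the critical points of
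$$|j(w)-j(w')|-\varphi(w)+\varphi(w')$$
off the diagonal. We will choose $j$, at first with values in a Hilbert space, so that the critical set of this function is exactly
$$R=\{(w,w')\in Z\times Z\mid d\ge r\}.$$
Assumption \ref{ass} provides a perturbation $\beta(w,w')$ which removes this critical set. The point is that $w-w'$ can be read off from the critical value of the variable $y$, so that $\beta$ can be realized by a perturbation of $F(y,w)$.

\subsection{A function on the space of pairs}
\begin{lemma}\label{lem:beta}
There are a vector field $\xi$ and an invariant smooth function $\beta$ on $U\times U$, the latter with compact support disjoint from the diagonal, such that $\xi\beta>0$ on $R$ and, at points of $R$,
\begin{equation}\label{eq:bc}
\xi d>0\ \text{ if } d=r,\qquad \xi t_1<0\ \text{ if } t_1=0,\qquad \xi t_2>0\ \text{ if } t_2=0.
\end{equation}
\end{lemma}
\begin{proof}
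Note that $W=R\cap\{t_1\le-2r\}$. The product structure gives an invariant function $\beta_0$ and a vector field $\xi_0$ on $W$, tangent to the side, with $\xi_0\beta_0>0$ everywhere, $\xi_0d>0$ on $\partial_0W$ and $\xi_0t_2>0$ on $\partial_1W$. Add to $\xi_0$ a small multiple of a field which equals $(-\nu(w),0)$ near the side. The three inequalities persist, and now $\xi_0t_1<0$ on $W\cap\{t_1\ge-2r-2\epsilon\}$ for some $0<\epsilon<r/2$. Extend $\beta_0$ to an invariant function on $U\times U$.

We claim that on $R\cap\{t_1\ge-3r\}$ there is a field $\xi_1$ which satisfies \eqref{eq:bc} and has $\xi_1t_1<0$ everywhere. These conditions are open and convex, so it is enough to satisfy them at each point. We use a vector $(-\nu(w),a)$. If $d=r$ and $t_2=0$, then $e\ne\nu(w')$, since otherwise $t(w)=r$. In this case $a=\Lambda(\nu(w')-e)$ works for large $\Lambda$. If only $d=r$ holds we take $a=-\Lambda e$, if only $t_2=0$ holds we take $a=\nu(w')$, and otherwise $a=0$.

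Let $\chi:\RR\to[0,1]$ be a smooth function equal to $1$ on $(-\infty,-2r-\epsilon]$ and to $0$ near $[-2r,\infty)$. The field $\xi=\chi(t_1)\xi_0+(1-\chi(t_1))\xi_1$ on $R$ satisfies \eqref{eq:bc}, and $\xi t_1<0$ wherever $t_1\ge-2r-2\epsilon$. Choose a smooth function $g$ which vanishes on $(-\infty,-2r-2\epsilon]$ and has positive derivative elsewhere, and put
$$\beta=\beta_0-\Lambda g(t_1).$$
The term $-\xi(g(t_1))$ is non-negative on $R$. Where $t_1\le-2r-\epsilon$, we have $\xi=\xi_0$ and hence $\xi\beta>0$. On the compact set where $t_1\ge-2r-\epsilon$, the term $-\xi(g(t_1))$ is positive, so $\xi\beta>0$ for large $\Lambda$. Finally, extend $\xi$, and cut off $\beta$ invariantly outside a neighborhood of $R$.
\end{proof}

\begin{lemma}\label{lem:B}
There is an invariant smooth function $B$ on $U\times U$ such that
$$B(w,w-w')-B(w',w-w')=\beta(w,w')\qquad\text{for all } w,w'\in U.$$
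\end{lemma}
\begin{proof}
Put $B(w,v)=\sum_{i\ge0}\beta(w-iv,\,w-(i+1)v)$. The support of $\beta$ is compact and avoids the diagonal. So all terms vanish when $|v|$ is small, and the number of non-zero terms is bounded when $w$ stays in a bounded set. Thus $B$ is smooth. The difference $B(w,v)-B(w-v,v)$ telescopes to $\beta(w,w-v)$.
\end{proof}

\subsection{Construction of the generating function}
Let $D_0\subset U$ be a closed ball around the origin which contains $Z^+$ in its interior, and let $D$ be the concentric ball whose radius is larger by $r$. The real Hilbert space $\CH=L^2(D)$ is an orthogonal representation of $G$. It contains each irreducible representation infinitely often, because $G$ acts freely on a non-empty open subset of $D$.

Choose a smooth radial function $\kappa\ge0$ on $U$ which vanishes for $|u|\ge r/2$ and has negative radial derivative for $0<|u|<r/2$. Define a smooth equivariant map
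$$j:D_0\to\CH,\qquad j(w)=\kappa(\,\cdot-w).$$

\begin{lemma}\label{lem:j}
The map $j$ has the following properties.
\begin{enumerate}
\item $|j(w)-j(w')|=\psi(d)$, where $\psi$ is smooth and positive on $(0,\infty)$, has positive derivative on $(0,r)$, and is constant on $[r,\infty)$.
\item $dj^*dj=\sigma^2\,\mathrm{id}_U$ for a constant $\sigma>0$, and $\la\partial_vj,\partial_v^2j\ra=0$ for all $v\in U$.
\item There is a constant $c$ such that the equivariant linear map $m:\CH\to U$, $m(y)=c\int_Du\,y(u)\,du$, satisfies $m(j(w))=\psi(r)\,w$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\la j(w),j(w')\ra=(\kappa*\kappa)(w-w')$, and $\kappa*\kappa$ is radial and vanishes outside the open ball of radius $r$. Let $v$ be a unit vector and let $\bar u$ be the reflection of $u$ in $v^\perp$. For $0<s<r$,
$$\frac{d}{ds}(\kappa*\kappa)(sv)=\int_{\la u,v\ra>0}\partial_v\kappa(u)\,\big(\kappa(sv-u)-\kappa(sv-\bar u)\big)\,du.$$
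The integrand is non-positive, and it is negative near $u=sv/2$. This proves (1). The form $dj^*dj$ is independent of $w$ and invariant under rotations, which gives the first part of (2). The second part follows by differentiating $|\partial_vj|^2$. Lastly, $\int u\,\kappa(u-w)\,du=(\int\kappa)\,w$, which proves (3).
\end{proof}

Choose a smooth function $f$ on $\RR$ with $f=0$ on $(-\infty,0]$, $f''>0$ on $(0,\infty)$ and $f'(r)>\sigma$. We set
$$\varphi=f\circ t,\qquad b(y,w)=B(w,m(y)).$$

For $\eta>0$, we call a finite dimensional invariant subspace $V\subset\CH$ \emph{$\eta$-large} if it contains the linear functions on $D$, and if the orthogonal projection $J:D_0\to V$ of $j$ satisfies $\|J-j\|_{C^3}\le\eta^2$. Such subspaces exist, since the derivatives of $j$ of order at most three take values in a compact subset of $\CH$. A finite dimensional invariant subspace containing an $\eta$-large one is again $\eta$-large. For an $\eta$-large $V$ and $0\le s\le\eta$, define
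\begin{equation}\label{eq:F}
F_s(y,w)=\la y,J(w)\ra-\varphi(w)+s\,b(y,w),\qquad y\in S(V),\quad t(w)<2r.
\end{equation}
We will show that $F=F_\eta$ has the required properties for all small $\eta$ and all $\eta$-large $V$.

The constants in the estimates below depend only on $j$, $\varphi$ and $B$, and not on $\eta$ or $V$. The gradient $\nabla_yb$ is a linear function on $D$, so it lies in $V$. Also $m\circ J=m\circ j$, so Lemma \ref{lem:j} (3) gives a constant $c_0>0$ with
\begin{equation}\label{eq:lip}
|J(w)-J(w')|\ge c_0|w-w'|.
\end{equation}

\subsection{Absence of double points}
The first lemma deals with pairs of points which come together.

\begin{lemma}\label{lem:near}
Let $\eta_i\to0$, let $V_i$ be $\eta_i$-large, and let $F^i$ be the function \eqref{eq:F} for $V_i$ and some $s_i\in[0,\eta_i]$. Suppose that $(y_i,w_i)\in S(V_i)\times Z^+$ and unit vectors $v_i\in U$ satisfy
$$\partial_wF^i(y_i,w_i)=0,\qquad y_i-\sigma^{-1}\partial_{v_i}j(w_i)\to0.$$
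If $|\bar w_i-w_i|\to0$, then $\partial^2_{v_i}F^i(y_i,\bar w_i)<0$ for all large $i$.
\end{lemma}
\begin{proof}
It is enough to treat subsequences along which $w_i\to w$ and $v_i\to v$. Then $y_i$ converges in $\CH$ to $y=\sigma^{-1}\partial_vj(w)$. The equation $\partial_wF^i=0$ becomes in the limit
$$\nabla\varphi(w)=dj_w^*\,y=\sigma v.$$
Hence $t(w)>0$ and $v=\nu(w)$. By Lemma \ref{lem:j} (2), the numbers $\partial^2_{v_i}F^i(y_i,\bar w_i)$ converge to $\la y,\partial_v^2j(w)\ra-f''(t(w))=-f''(t(w))<0$.
\end{proof}

For pairs which stay apart, we use the function
$$h(w,w')=\psi(d)-\varphi(w)+\varphi(w').$$

\begin{lemma}\label{lem:h}
Every critical point of $h$ in $Z^+\times Z^+$ with $w\neq w'$ lies in $R$. Moreover $\xi h\ge0$ on a neighborhood of $R$.
\end{lemma}
\begin{proof}
At a critical point we have $\nabla\varphi(w)=\psi'(d)\,e=\nabla\varphi(w')$. Suppose $d<r$. Then $\psi'(d)>0$, so $t_1,t_2>0$, $f'(t_1)=f'(t_2)$ and $\nu(w')=e$. The first equality gives $t_1=t_2$, whereas the second gives $t_1=t_2+d$. This is impossible, so $d\ge r$. Then both gradients vanish, and $w,w'\in Z$.

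For the second statement, we have
$$\xi h=\psi'(d)\,\xi d-f'(t_1)\,\xi t_1+f'(t_2)\,\xi t_2.$$
Near a point of $R$, each term either vanishes identically or is non-negative by \eqref{eq:bc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
We prove (1)--(4) for all small $\eta$ and all $\eta$-large $V$.

(1) On $S(V)\times\partial Z^+$ we have $\partial_\nu F_s\le\sigma-f'(r)+O(\eta)<0$ for all $s\in[0,\eta]$.

(2) We again treat all $s\in[0,\eta]$. Suppose that $(y,w)$ is a zero of $\partial_wF_s$ which is not regular. Then for some unit vector $v\in U$ the function $\partial_vF_s$ has a critical point at $(y,w)$. Thus $\partial_v^2F_s(y,w)=0$, and the vector
$$\partial_vJ(w)+s\,\partial_v\nabla_yb(y,w)=\partial_vj(w)+O(\eta)$$
is a multiple of $y$. After changing the sign of $v$ if necessary, $y=\sigma^{-1}\partial_vj(w)+O(\eta)$. By Lemma \ref{lem:near}, this cannot happen for arbitrarily small $\eta$.

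(3) Suppose that along a sequence $\eta\to0$ there are $\eta$-large spaces $V$ and points $(y,w)\ne(y,w')$ of $L_{F_\eta}$ with the same image. For a function $a$ of $w$, we write $\Delta a=a(w)-a(w')$. The equality of the two covectors says that $\Delta J+\eta\,\Delta\nabla_yb$ is a multiple of $y$. The second term is $O(\eta d)$, so by \eqref{eq:lip} this vector is not zero. After interchanging $w$ and $w'$ if necessary,
\begin{equation}\label{eq:y}
y=\frac{\Delta J+\eta\,\Delta\nabla_yb(y,\cdot)}{|\Delta J+\eta\,\Delta\nabla_yb(y,\cdot)|}=\frac{\Delta J}{|\Delta J|}+O(\eta).
\end{equation}
We pass to a subsequence along which $(w,w')$ converges, and distinguish two cases.

Suppose first that $d\to0$. Then $\Delta J/d-\partial_ej(w)\to0$, and so $y-\sigma^{-1}\partial_ej(w)\to0$ by \eqref{eq:y}. The function $\partial_eF_\eta(y,\cdot)$ vanishes at both $w$ and $w'$. By Rolle's theorem $\partial_e^2F_\eta(y,\cdot)$ vanishes somewhere on the segment between them. This contradicts Lemma \ref{lem:near}.

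Suppose next that the limit is off the diagonal. We work on a fixed compact neighborhood of it which avoids the diagonal, and let the constants depend on this neighborhood. For $0\le s\le\eta$, the map
$$y\longmapsto\frac{\Delta J+s\,\Delta\nabla_yb(y,\cdot)}{|\Delta J+s\,\Delta\nabla_yb(y,\cdot)|}$$
from $S(V)$ to itself has Lipschitz constant $O(\eta)$. So it has a unique fixed point $Y_s(w,w')$, which depends smoothly on $(s,w,w')$. We have $Y_0=\Delta J/|\Delta J|$, and implicit differentiation gives $Y_s-Y_0=O(s)$ in the $C^1$ norm. Put
$$h_s(w,w')=F_s(Y_s,w)-F_s(Y_s,w').$$
By construction $Y_s$ is a critical point of $F_s(\cdot,w)-F_s(\cdot,w')$ on $S(V)$. This has two consequences. First, our double point has $y=Y_\eta(w,w')$ by \eqref{eq:y}, and therefore $(w,w')$ is a critical point of $h_\eta$. Secondly, $\partial_sh_s=\Delta b(Y_s,\cdot)$. Integrating in $s$, and using $h_0=|\Delta J|-\Delta\varphi$ and $\|J-j\|_{C^3}\le\eta^2$, we obtain
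\begin{equation}\label{eq:exp}
h_\eta=h+\eta\,\tilde\beta+O(\eta^2)\quad\text{in the $C^1$ norm},\qquad \tilde\beta=\Delta b\Big(\frac{\Delta j}{\psi(d)},\cdot\Big).
\end{equation}
In particular the limit of $(w,w')$ is a critical point of $h$, so it lies in $R$ by Lemma \ref{lem:h}.

By Lemma \ref{lem:j} (3),
$$\tilde\beta(w,w')=B(w,v)-B(w',v),\qquad v=\frac{\psi(r)}{\psi(d)}\,(w-w').$$
For $d\ge r$ the factor $\psi(r)/\psi(d)$ equals $1$ and has zero derivative. Hence, by Lemma \ref{lem:B}, the functions $\tilde\beta$ and $\beta$ have the same differential at each point of $R$. By Lemmas \ref{lem:beta} and \ref{lem:h}, there are a constant $c_1>0$ and a neighborhood of the limit point on which $\xi\tilde\beta\ge c_1$ and $\xi h\ge0$. There \eqref{eq:exp} gives
$$\xi h_\eta\ge c_1\eta-O(\eta^2)>0$$
for small $\eta$. This contradicts the fact that $(w,w')$ is a critical point of $h_\eta$.

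(4) Since (1) and (2) hold for all $s\in[0,\eta]$, the manifold $L_{F_\eta}$ is diffeomorphic to $L_{F_0}$. The equation $dJ_w^*\,y=\nabla\varphi(w)$ defines a bundle of affine subspaces of $V$ over $Z^+$, and by (2) it is transverse to $S(V)\times Z^+$. So $L_{F_0}$ is the boundary of the compact manifold
$$\Omega=\{(y,w)\in V\times Z^+\mid dJ_w^*\,y=\nabla\varphi(w),\ |y|\le1\}.$$
Each affine subspace has a unique point of least norm, so $\Omega$ deformation retracts to a copy of its image in $Z^+$. This least norm is $0$ on $Z$. On the collar $\{0\le t\le r\}$ it is $f'(t)\,n$, where $n=\sigma^{-1}+O(\eta^2)$ in the $C^1$ norm. As $f''>0$ on $(0,r]$ and $f'(r)>\sigma$, it crosses the value $1$ exactly once, transversely, on each normal segment. The image of $\Omega$ is therefore diffeomorphic to $Z$.

Finally, fix a small $\eta$ and an $\eta$-large $V_0$, and choose $k$ such that $V_0$ embeds in $k$ copies of the regular representation. Any representation containing these $k$ copies is isomorphic to an invariant subspace of $\CH$ containing $V_0$, and such a subspace is $\eta$-large.
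\end{proof}

\section{Domains with prescribed fixed point sets}\label{sec:dom}
Fix a separating family $\CF$. In this section we find an invariant domain whose isotropy groups lie in $\CF$ and which satisfies Assumption \ref{ass}. We start from the following theorem of Oliver.

\begin{theorem}[\cite{O}]\label{thm:oliver}
There is a smooth action of $G$ on a closed disc whose $H$-fixed set is contractible for $H\in\CF$ and empty for $H\notin\CF$.
\end{theorem}

\subsection{Equivariant Whitehead torsion}
We recall what we need from \cite{I1} and \cite{Lu}. Let $K$ be a finite group. Compact smooth $K$-manifolds are regarded as finite $K$-complexes by means of smooth equivariant triangulations \cite{I2}. A $K$-homotopy equivalence of finite $K$-complexes has an equivariant Whitehead torsion, which satisfies the usual composition and sum formulae. The equivalence is \emph{simple} if its torsion vanishes.

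In our applications all non-empty fixed sets are simply connected. The torsion of an inclusion $A\subset A'$ then has one component for each conjugacy class of subgroups $H$ with $A^H\ne\emptyset$. This component is the ordinary Whitehead torsion of the based acyclic complex of $\ZZ[N_K(H)/H]$-modules
\begin{equation}\label{eq:tors}
C_*\big((A')^H,\ A^H\cup(A')^{>H}\big),
\end{equation}
where $(A')^{>H}$ is the set of points whose isotropy group strictly contains $H$.

For a $K$-contractible complex $A$, we write $\tau^K(A)$ for the torsion of the map from $A$ to a point. It vanishes for a ball in a representation, since this is a cone. We use the following form of the product formula, which is obtained from the sum formula by induction on cells. Let $A$ and $C$ be finite $K$-complexes, and suppose that $A$ is $H$-contractible for each isotropy group $H$ of $C$. Then the projection $C\times A\to C$ is a $K$-homotopy equivalence, with torsion
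\begin{equation}\label{eq:prod}
\sum_{\text{cells }K/H\times D^i\text{ of }C}(-1)^i\,\mathrm{ind}_H^K\,\tau^H(A).
\end{equation}
If $C$ is $K$-contractible, the signed number of its cells of type $K/H$ is $1$ for $H=K$ and $0$ otherwise. Hence, for $K$-contractible $A$ and $C$,
\begin{equation}\label{eq:add}
\tau^K(C\times A)=\tau^K(C)+\tau^K(A).
\end{equation}

We also need the equivariant $s$-cobordism theorem, in the following special case.

\begin{theorem}[\cite{BQ,R,ArK}]\label{thm:scob}
Let $Y$ be a compact smooth $G$-cobordism from $\partial_0Y$ to $\partial_1Y$, with a given equivariant product structure on its side, which may be empty. Assume that
\begin{enumerate}
\item each non-empty $Y^H$ is a simply connected $h$-cobordism of dimension at least $6$;
\item each non-empty $Y^K$ has codimension at least $3$ in $Y^H$ whenever $H\subsetneq K$;
\item the inclusion $\partial_0Y\subset Y$ is simple.
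\end{enumerate}
Then the product structure extends equivariantly over $Y$.
\end{theorem}

Recall that this is proved one orbit type at a time. Once a neighborhood of $Y^{>H}$ has been trivialized, its complement in $Y^H$ is a free $N_G(H)/H$-cobordism with trivialized side. By (1) and (2) its quotient is an $h$-cobordism with fundamental group $N_G(H)/H$, and its torsion is that of \eqref{eq:tors}. The classical relative $s$-cobordism theorem applies to it, and the resulting product structure extends to a tubular neighborhood.

\subsection{Construction of the domain}
The disc in Theorem \ref{thm:oliver} may have non-zero torsion for some $K\in\CF$. We remove it by taking a model of the join of the disc with itself.

\begin{lemma}\label{lem:Z}
There are an orthogonal representation $U$, containing six copies of the regular representation, and an invariant domain $Z\subset U$ such that
\begin{enumerate}
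\item $Z^H$ is empty for $H\notin\CF$;
\item $Z^H$ is contractible with simply connected boundary for $H\in\CF$;
\item $\tau^K(Z)=0$ for $K\in\CF$.
\end{enumerate}
\end{lemma}
\begin{proof}
Embed the disc of Theorem \ref{thm:oliver} equivariantly in an orthogonal representation $U_1$, and thicken it to an invariant domain $A\subset U_1$ of the same $G$-homotopy type. Let $D_1\subset U_1$ be a ball around the origin containing $A$ in its interior. Let $D_2$ be the unit ball in the sum $U_2$ of six regular representations. Put
$$A'=(A\times D_1)\cup(D_1\times A),\qquad U=U_1\oplus U_1\oplus U_2,$$
and let $Z$ be obtained from $A'\times D_2$ by rounding the corners equivariantly. Rounding does not change the equivariant simple homotopy type.

Property (1) is clear. For $H\in\CF$, the set $(A')^H$ is a union of two contractible complexes along the contractible complex $A^H\times A^H$. So it is contractible, and so is $Z^H$. Since $\dim D_2^H\ge6$, the boundary of $(A')^H\times D_2^H$ is simply connected by van Kampen's theorem. This proves (2). For $K\in\CF$ all these spaces are $K$-contractible, because $\CF$ is closed under subgroups. The sum formula and \eqref{eq:add} give
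$$\tau^K(Z)=\tau^K(A\times D_1)+\tau^K(D_1\times A)-\tau^K(A\times A)=\tau^K(A)+\tau^K(A)-2\tau^K(A)=0.$$
This proves (3).
\end{proof}

\begin{prop}\label{prop:ass}
The domain $Z$ satisfies Assumption \ref{ass}.
\end{prop}
\begin{proof}
Let $C$ be either $\partial Z^-$ or $Z^-$, and let $W_C$ be the part of the cobordism \eqref{eq:W} lying over $C$. We check conditions (1)--(3) of Theorem \ref{thm:scob} for $W_C$.

If $H\notin\CF$, then $W_C^H$ is empty. If $H\in\CF$, then $W_C^H$ is a bundle over the simply connected manifold $C^H$, and its fiber is $Z^H$ with an open ball removed. By Lemma \ref{lem:Z} (2), excision and Poincar\'e--Lefschetz duality, this fiber is a simply connected $h$-cobordism. Hence so is $W_C^H$. Its dimension is $2\dim U^H-1$ or $2\dim U^H$, according to the choice of $C$. Since $U$ contains six regular representations, we have $\dim U^H\ge6$, and $\dim U^H-\dim U^K\ge6$ for $H\subsetneq K$. This gives (1) and (2).

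For (3), let $N=\{(w,w')\in C\times Z\mid d\le r\}$, which is the product of $C$ with a ball in $U$. All isotropy groups of $C$ lie in $\CF$. By \eqref{eq:prod} and Lemma \ref{lem:Z} (3), both projections $N\to C$ and $C\times Z\to C$ are simple $G$-homotopy equivalences. Therefore the inclusion $N\subset C\times Z$ is simple. By excision, the based complexes \eqref{eq:tors} for this inclusion are the same as those for $\partial_0W_C\subset W_C$. So the latter inclusion is simple as well.

Now apply Theorem \ref{thm:scob} to $W_{\partial Z^-}$, which has empty side. This gives a product structure on the side of $W$, and a second application extends it over $W$.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
There are finitely many separating families, so it is enough to find $k$ for a given $\CF$. Take $Z$ from Lemma \ref{lem:Z}. By Proposition \ref{prop:ass}, Theorem \ref{thm:gen} provides an integer $k$, which we may take to be at least $7$, and a function $F$ for each $V$ as in the statement. Then $L=\iota_F(L_F)$ is a closed, embedded, invariant exact Lagrangian submanifold of $T^*S(V)$. It is $G$-diffeomorphic to $L_F\subset S(V)\times Z^+$.

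If $H\notin\CF$, then $(Z^+)^H$ is empty, and hence so is $L^H$. If $H\in\CF$, choose $y\in S(V)^H$, and let $w$ be a maximum of $F(y,\cdot)$ on $(Z^+)^H$. By Theorem \ref{thm:gen} (1), it is an interior point. The gradient of $F(y,\cdot)$ at $w$ is $H$-invariant and orthogonal to $U^H$, so it vanishes. Thus $(y,w)\in L_F^H$, and $L^H$ is non-empty.

Finally, $L$ is a homotopy sphere by Theorem \ref{thm:AK}. It has dimension at least $6$, and it bounds a contractible manifold by Theorem \ref{thm:gen} (4). By the $h$-cobordism theorem it is diffeomorphic to the standard sphere.
\end{proof}

\begin{remark}
For $y\in S(V)^G$, the points of $L\cap T_y^*S(V)$ are the critical points of the invariant function $F(y,\cdot)$ on $Z^+$. The orbifold $[Z^+/G]$ has the real homology of a point, just like the quotient of a linear disc. But an invariant function on a linear disc which decreases towards the boundary always has a critical point with isotropy group $G$, and for $G\notin\CF$ a function on $Z^+$ never does.
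\end{remark}

\section{Nearby Lagrangians of general orbifolds}\label{sec:orb}
Let $\bX$ now be a closed connected effective orbifold of dimension $n$, not necessarily a global quotient.

\begin{definition}
A \emph{nearby Lagrangian} $\bL\subset T^*\bX$ is a non-empty compact subset whose preimage in every uniformizing chart is a Lagrangian submanifold, and on which the Liouville form is the differential of a function. It carries the orbifold structure given by these preimages.
\end{definition}

For $\bX=[M/G]$ this agrees with the definition in Section \ref{sec:gq}, since a primitive of $\lambda|_L$ can be averaged over $G$.

As in \cite{CH}, we pass to the orthonormal frame bundle $P$ of $\bX$. It is a closed manifold on which $O(n)$ acts with finite stabilizers, and $\bX=[P/O(n)]$ \cite[Theorem 1.23]{ALR}. The pull-back of $T^*\bX$ to $P$ is the subbundle of $T^*P$ consisting of the covectors which annihilate the orbits. On this subbundle the Liouville form of $T^*P$ is the pull-back of that of $T^*\bX$. The preimage $\widetilde L$ of $\bL$ is therefore a closed invariant submanifold of $T^*P$ on which the Liouville form is exact. Its dimension is $n+\dim O(n)=\dim P$, so it is Lagrangian, and $\bL=[\widetilde L/O(n)]$. We say that $\bL\to\bX$ is a \emph{homotopy equivalence of orbifolds} if $\widetilde L\to P$ is an $O(n)$-homotopy equivalence.

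\begin{theorem}\label{thm:orb}
Let $\bL\subset T^*\bX$ be a nearby Lagrangian.
\begin{enumerate}
\item If all isotropy groups of $\bX$ are solvable, then $\bL\to\bX$ is a homotopy equivalence of orbifolds.
\item In general, $\bL\to\bX$ induces isomorphisms on the real homology of the quotient spaces, and on that of the quotient spaces of the inertia orbifolds.
\end{enumerate}
\end{theorem}
\begin{proof}
The group $O(n)$ permutes the components of $P$ transitively, so $\widetilde L$ meets every component of $T^*P$. Thus $\widetilde L$ is a nearby Lagrangian for $(P,H)$ for each finite subgroup $H\subset O(n)$. By Theorem \ref{thm:solv}, the map $\widetilde L^H\to P^H$ is a homotopy equivalence whenever $H$ is finite and solvable. Under the hypothesis of (1), both fixed sets are empty for all other closed subgroups. The equivariant Whitehead theorem for $O(n)$ then proves (1).

The inertia orbifold of $\bX$ is the disjoint union of the orbifolds $[P^g/C(g)]$. Here $g$ runs over representatives of the conjugacy classes of elements of finite order in $O(n)$, and $C(g)$ is the centralizer. The same description holds for $\bL$. Cyclic groups are solvable, so each $C(g)$-map $\widetilde L^g\to P^g$ is a homotopy equivalence, and hence an isomorphism on Borel equivariant homology. Since all stabilizers are finite, Borel homology with real coefficients is the homology of the quotient space. This proves (2), the first assertion being the case $g=1$.
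\end{proof}

\begin{remark}
Under the hypotheses of \cite{CH}, the Morse--Smale--Witten complex of an orbifold computes the real homology of its quotient space. By Theorem \ref{thm:orb} (2), neither this homology nor the Chen--Ruan cohomology groups can distinguish a nearby Lagrangian from the zero section. Example \ref{ex:A5} shows that the two can nevertheless have different isotropy groups.
\end{remark}

\end{document}
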